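\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\let\epsilon\varepsilon
\let\phi\varphi
\def\cC{{\mathcal C}}
\def\mm{{\mathfrak m}}
\def\ee{{\mathfrak e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Defect and Local Uniformization in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cutkosky and Mourtada showed that the multiplicity of a hypersurface can be lowered along a rank one valuation if a finite projection is defectless and embedded local uniformization holds on its base. For hypersurfaces of dimension four in characteristic $p\ge 7$ we remove both hypotheses, allow any valuation, and lower the multiplicity to one. This proves local uniformization in dimension four over algebraically closed fields of characteristic $p\ge 7$.
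\end{abstract}

\maketitle

\section{Introduction}

This paper concerns reduction of multiplicity along a valuation in the presence of defect. We show that in dimension four and characteristic $p\ge 7$ the multiplicity of a hypersurface can always be brought down to one.

Throughout, $k$ is an algebraically closed field of characteristic $p>2$. An algebraic local ring of a function field $L/k$ is a localization of a finitely generated $k$-algebra with quotient field $L$.

\begin{Definition}
A valuation $\nu$ of $L/k$ admits local uniformization if every algebraic local ring of $L$ dominated by $\nu$ is contained in a regular one dominated by $\nu$. We call $\nu$ real if it has rank one and residue field $k$.
\end{Definition}

Let $f\in k[x_1,\ldots,x_m]$ be irreducible, and monic and separable in $x_m$. Let $\nu$ be a real valuation centered at the origin of $f=0$. Cutkosky and Mourtada (Theorem 7.1 \cite{CM}) lower $\ord f(0,\ldots,0,x_m)$, if it exceeds one, by a birational transform along $\nu$. They assume that embedded local uniformization holds in dimension $m-1$, and that $\nu$ has no defect over $k(x_1,\ldots,x_{m-1})$. San Saturnino \cite{Sa} has a similar result. The first case beyond resolution of threefolds is $m=5$. We prove the following (Theorem \ref{Main}).
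\begin{quote}
\emph{If $p\ge7$, every valuation of a function field of dimension four over $k$ admits local uniformization.}
\end{quote}
Thus for $m\le 5$ and $p\ge 7$ neither assumption is needed, and the order can be lowered to one (Corollary \ref{Cor}). Our transform is a regular algebraic local ring, whereas that of \cite{CM} is a polynomial ring.

Local uniformization is due to Zariski \cite{Z} in characteristic zero. In dimension three it is due to Abhyankar \cite{A} for $p>5$, and to Cossart and Piltant \cite{CP1}, \cite{CP2}, \cite{CP3} in general. Knaf and Kuhlmann \cite{KK} proved it for Abhyankar valuations, and Temkin \cite{T1} proved it after a purely inseparable extension. Perry and Schreieder \cite{PS} have recently reported on resolution in large characteristic; we make no use of their work. Abhyankar's proof starts from the method of Albanese, which bounds multiplicities by $d!$ in dimension $d$. That method rules out defect only for $p>d!$, which means $p\ge 29$ when $d=4$. We deal with the defect directly. Its role as an obstruction is explained by Kuhlmann in \cite{Ku}.

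The aim of the proof is to write the completed function field as the completion of a field $E(y)$. As in \cite{T1}, it suffices to show that such a presentation survives the adjunction of a $p$-th root of a function $f$. Each key polynomial of $y$ over $E$ (\cite{Mc}, \cite{V}) gives a new presentation in which the order of $df$ is smaller. If the key polynomials stop too early, we are left with an additive polynomial whose image has no optimal approximation, in the sense of \cite{DK}. We then exchange $y$ with a variable of $E$. This may require a second exchange inside $E$. These exchanges, in Sections \ref{Sys} and \ref{Elim}, are the main new step.

Several tools are adapted from earlier work. Lemma \ref{Cohen} is a normed form of the Teichm\"uller--Cohen construction of coefficient fields. Our norm on differentials is the K\"ahler seminorm of \cite{T2}. Lemma \ref{Slope} is in the spirit of Giraud's theorem for surfaces \cite{G}, and Lemma \ref{Add} is a variant of a lemma of Kaplansky \cite{Ka}. The descent from the henselization follows \cite{CP1}.

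We do not obtain the full conjecture. The numerical inequalities of Section \ref{Elim} require $p\ge7$, and we can control only two successive exchanges. The primes $2,3,5$ and the dimensions greater than four are not treated.

\section{Coefficient fields}

We write real valuations multiplicatively, $|a|=e^{-\nu(a)}$. The completion $K$ of a function field of dimension $d$ at a real valuation satisfies $[K:K^p]\le p^d$. If equality holds, we call $K$ a \emph{complete function field of dimension $d$}. It is \emph{Abhyankar} if its rational rank is $d$. In that case it is the completion of a field $k(t_1,\ldots,t_d)$ with the $\nu(t_i)$ rationally independent, by Theorem 1.1 \cite{KK}. A discretely valued complete function field has dimension one.

Let $F$ be a complete field with $[F:F^p]<\infty$. A $p$-basis $b$ of $F$ is \emph{$C$-orthogonal} if $|a_I^pb^I|\le C|\sum_Ja_J^pb^J|$ always holds, the entries of $I$ and $J$ being less than $p$. Every $p$-basis is $C$-orthogonal for some $C$.

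\begin{Lemma}\label{Basis}
For $C>1$ and $a\notin F^p$ there is a $C$-orthogonal $p$-basis with $b_1\in a+F^p$.
\end{Lemma}

\begin{proof}
Let $F^p\subset F'\subset F$ and $b\in F\setminus F'$. Then $\delta=\dist(b,F')>0$. If $\beta$ has degree less than $p$ over $F'$, then $|b-\beta|\ge\delta$, since the conjugates of $\beta$ are equidistant from $b$ and their mean lies in $F'$. Factoring, we get
$$\Big|\sum_{j<p}a_jb^j\Big|\ge(\delta/|b|)^{p-1}\max_j|a_jb^j|\qquad(a_j\in F').$$
Translating $b$ by an element of $F'$ brings $\delta/|b|$ close to 1. Start with $F'=F^p$ and $b=a$, and repeat with $F'(b)$.
\end{proof}

\begin{Lemma}\label{Cohen}
Let $b$ be $C$-orthogonal, let $B$ be a Banach ring of characteristic $p$, and let $C^3\theta<1$. Suppose that $s:F\to B$ is additive, $s(1)=1$, and that $\beta_i\in B$ are given, with
$$\|s(a)\|\le|a|,\quad\|s(aa')-s(a)s(a')\|\le\theta|aa'|,\quad\|\beta_i-s(b_i)\|\le\theta|b_i|.$$
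Then there is a ring homomorphism $\iota:F\to B$ with $\iota(b_i)=\beta_i$ and $\|\iota-s\|\le C\theta$.
\end{Lemma}

\begin{proof}
Put $(Ts)(\sum a_I^pb^I)=\sum s(a_I)^p\beta^I$. Then $\|Ts-s\|\le C\theta$ and $\|Ts-Ts'\|\le C\|s-s'\|^p$. Hence $T^ns$ converges to an additive map $\iota=T\iota$ within $C\theta$ of $s$. The number $m=\sup\|\iota(aa')-\iota(a)\iota(a')\|/|aa'|$ is at most $C\theta$. Expanding $a$ and $a'$ in the basis and using $\iota=T\iota$ gives $m\le C^2m^p$. Thus $m=0$.
\end{proof}

Taking $s$ to be the identity, we see that $F(f^{1/p})\cong F(f'^{1/p})$ when $f'$ is close to $f\notin F^p$. With Krasner's lemma, this shows that a finite extension of a complete function field is again one.

Write $B\langle x/\rho\rangle$ for the ring of series $\sum g_jx^j$ with $\|g_j\|\rho^j\to0$, with the Gauss norm. Suppose that $B$ is obtained from $F$ by adjoining such variables. A \emph{form} on $B$ is an element of $\bigwedge^i\Omega_{B/B^p}$ with $i\ge1$. We give forms the largest ultrametric seminorm such that $\|g_0\,dg_1\wedge\cdots\wedge dg_i\|\le\prod\|g_j\|$. For a $C$-orthogonal basis the derivations $b_j\partial/\partial b_j$ have norm at most $C$. So, up to a factor tending to 1 with $C$, the exterior products of the $db_j/b_j$ and the $dx$ are an orthogonal basis, with $\|db_j/b_j\|=1$ and $\|dx\|=\rho$. In particular the exterior product is a perfect pairing of normed modules, and
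\begin{gather}
\|dg\|=\inf_h\|g-h^p\|,\label{dist}\\
\Big\|\sum_j\Big(\omega_j+\omega_j'\wedge\frac{dx}x\Big)x^j\Big\|=\max_j\,\max(\|\omega_j\|,\|\omega'_j\|)\,\rho^j.\label{gauss}
\end{gather}
For functions and forms we abbreviate $[\omega]=\log\|\omega\|$.

\section{Rulings and key polynomials}

\begin{Lemma}\label{Step}
Let $x$ lie in a complete extension $K$ of $F$, and let $\rho_0=\dist(x,F)$. Suppose that $|x-\alpha|<\rho_0$ for some $\alpha$ algebraic over $F$. Choose $\alpha$ of least degree $n$, with minimal polynomial $Q$. Let $B=F\langle(x-c)/\rho\rangle$, where $c\in F$ and $|x-c|<\rho$.
\begin{enumerate}
\item $|Q(x)|<\rho_0^n$, and $|h(x)|\ge(\rho_0/\rho)^n\|h\|_B$ if $\deg h<n$.
\item For $|Q(x)|<\sigma<\rho_0^n$, complete $F[x]$ for the norm $\|\sum h_jQ^j\|=\max|h_j(\alpha)|\sigma^j$, where $\deg h_j<n$. The result is a ring $B'=F'\langle Q/\sigma\rangle$ with $F'\cong F(\alpha)$. The maps $B\to B'\to K$ do not increase norms.
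\item A derivation of $B$ of norm $\le1$ extends to one of $B'$ of norm $\le\rho^n/\sigma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\deg h<n$, the roots of $h$ are at distance $\ge\rho_0$ from $x$. So $|h(\alpha)|=|h(x)|\ge(\rho_0/\rho)^n\|h\|_B$. The conjugates of $\alpha$ are at distance $\le\rho_0$ from $x$, because every disc with center in $F$ which contains $x$ contains them. This gives (1), and also $\|\sum h_jQ^j\|_B=\max\|h_j\|_B\rho^{nj}$.

Let $\rho$ decrease to $\rho_0$. We find that the norm in (2) is submultiplicative, and that $s(h(\alpha))=h(x)$, for $\deg h<n$, satisfies Lemma \ref{Cohen} with $\theta=\sigma/\rho_0^n$. Choose $C$ near 1. Then $\sum a_jQ^j\mapsto\sum\iota(a_j)Q^j$ is within $C\theta<1$ of an isometric bijection, and so is one itself. This proves (2). For (3), differentiate $h_jQ^j$ and use (1).
\end{proof}

Let $K$ be a complete function field of dimension $d$. A \emph{ruling} of $K$ is a pair $(F,x)$, where $F\subset K$ is a complete function field of dimension $d-1$, the field $F(x)$ is dense in $K$, and $|K^\times|/|F^\times|$ is torsion. Its \emph{discs} are the rings $B=F\langle(x-c)/\rho\rangle$ with $c\in F$ and $|x-c|<\rho$. They are subrings of $K$ by Weierstrass preparation, since $x$ is transcendental over $F$. The \emph{thickness} of $B$ is $\log(\|\omega\|_B/|\omega|)$, where $\omega$ generates the $d$-forms on $B$. We give $K$ thickness 0. Writing a polyvector as $\eta\mapsto\eta\wedge\eta'/\omega$ shows the following.
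\begin{equation}\label{growth}
\parbox{.8\textwidth}{Under an inclusion of discs which does not increase norms, from thickness $t$ to thickness $t'$, the norm of a polyvector grows by at most $e^{t-t'}$.}
\end{equation}

No algebraic element over $F$ is nearest to $x$, by the conditions on the value group and the residue field. Call the ruling \emph{final} if no algebraic $\alpha$ has $|x-\alpha|\le\dist(x,F)$. Then this distance is not attained, and $F$ is not discretely valued. If the ruling is not final, Lemma \ref{Step} applies with $n\ge2$ and gives a new ruling $(F',Q)$. We call this a \emph{step}.

Starting from any disc, shrink the radius to $\dist(x,F)$, take a step if possible, continue with the rings $B'$ and the smaller discs of $(F',Q)$, and repeat. We obtain a nested family of discs, called a \emph{path}. It is \emph{infinite} if it has infinitely many steps. Otherwise it ends with a final ruling. Between steps the thickness is $\log\rho$ plus a constant. It is continuous across a step by Lemma \ref{Step}(3). So we index the discs $B_t$ of a path by their thickness, omitting the times of the steps. We write $[\omega]_t$ for the logarithm of the norm on $B_t$, and $[\omega]_0=\log|\omega|$. \emph{Slope} means derivative with respect to $t$, and ``later'' means for smaller $t$.

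\begin{Lemma}\label{Slope}
Let $\omega\ne0$ be a function or form on a disc of a path. Then $[\omega]_t$ is continuous, and between steps it is convex and piecewise linear with integer slopes. Let $\mu$ be the last slope before a step and $\mu'$ the first slope after it. Then $\mu'\le\mu/2$ for a function, and $\mu'\le\max(1,\mu-1)$ for a closed form. Finally, $t\to0$ and $[\omega]_t\to[\omega]_0$ along the path.
\end{Lemma}

\begin{proof}
Between steps use (\ref{gauss}). A function of slope $\mu$ is a unit times a polynomial of degree $\mu$, whose $Q$-adic expansion has degree $\le\mu/n$. This settles the case of functions.

For a form, take $B_t$ just before the step. Pair $\omega$ with a polyvector $\xi$ of $F$, or with $\xi\wedge\partial/\partial x$, which nearly attains the norm of its dominant term. We get a function of slope $\lambda\le\mu$. If $\omega$ is closed and $\mu=2$, then $2\omega_2=\pm d\omega_2'$ in (\ref{gauss}), so we can take $\lambda=1$. After the step this function has slope $\le\lambda/2$. By (\ref{growth}), $[\omega]$ is continuous at the step and $\mu'\le\lfloor\lambda/2\rfloor+1$, as required.

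Each nonzero function eventually becomes a unit. On an infinite path its slope reaches 0, and on a final ruling its zeros lie outside the small discs. So $\bigcup B_t$ is a dense subfield of $K$, on which the norms converge to $|\cdot|$. It contains $C$-orthogonal $p$-bases of $K$ for all $C>1$. Expanding $\omega$ in them gives the last assertion.
\end{proof}

The \emph{slope of $f\in K\setminus K^p$} is that of $[df']_t$ for small $t$, where $f'\in\bigcup B_t$ and $|df-df'|<|df|$. A path is \emph{clean} if every $f$ eventually has slope $\le1$. Infinite paths are clean by Lemma \ref{Slope}. On a final ruling the slope is eventually constant. It is 1 or a multiple of $p$, since otherwise $\partial f'/\partial x$ would have a zero in every disc.

\begin{Lemma}\label{Linear}
Suppose that $f\in B_t$ and that $[df]$ is linear of slope $0$ or $1$ near $t$. Then we can write $B_t=F\langle x/\rho\rangle$ so that, for some $h$, the element $f-h^p$ lies in $F$ or equals $x$, respectively. In particular $K(f^{1/p})$ has a ruling. On $B_t$ and all later discs, every $1$-form $\omega$ satisfies
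\begin{equation}\label{quot}
\inf_z\,[\omega+z\,df]=[df\wedge\omega]-[df].
\end{equation}
\end{Lemma}

\begin{proof}
If the slope is 1, subtracting a $p$-th power makes the linear term of $f$ strictly dominant. If it is 0, subtracting a $p$-th power makes the constant term strictly dominant and equal to $b_1$ in Lemma \ref{Basis}. We then change the coefficient field by Lemma \ref{Cohen}, with $\beta_1=f-h^p$. On the later discs the dominant terms of $df$ have degree $\le1$. So there are derivations $\partial$ with $\partial f=1$ and norm arbitrarily near $1/\|df\|$. Take $z=-\langle\partial,\omega\rangle$.
\end{proof}

The \emph{length} of a presentation $B_t=F\langle x/\rho\rangle$ is $\ell=\log(\rho\,|\partial/\partial x|)$, the operator norm being taken on $K$. We have $\ell\le t$ by (\ref{growth}). On a final ruling $\ell=t$, as one sees by differentiating the elements $x-c$.

\begin{Lemma}[Exchange]\label{Exch}
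Let $(E,y)$ be a ruling of $K$. Let $B=F\langle x/\rho\rangle$ be a disc of $E$ of length $\ell$, and let $c\in B$ satisfy $|y-c|\le\sigma$. Let $E'$ be the closure of $F(y-c)$. Then $B'=E'\langle x/\rho\rangle$ is a disc of $K$ of thickness $\ge\ell$. The map $B\langle(y-c)/\sigma\rangle\to B'$ does not increase norms.
\end{Lemma}

\begin{proof}
The pair $(E',x)$ is a ruling of $K$, and its derivation $\partial/\partial x$ extends that of $E$. So $B'$ has length $\ge\ell$.
\end{proof}

\begin{Lemma}\label{Length}
Let $(B_t)$ be an infinite path in a field of dimension $2$ or $3$.
\begin{enumerate}
\item In dimension $2$, let $a\in\bigcup B_t$ and put $\phi(t)=[da]_t-[da]_0$. Let $\ell(t)$ be the length of a presentation given by Lemma \ref{Linear} for $a$, and let $\kappa=\limsup_{t\to0}\ell(t)/t$. Then $\phi(t)$ and $t-\phi(t)$ are at most $(\kappa+o(1))t$. In particular $\kappa\ge1/2$.
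\item In either dimension, there are presentations with $\ell\ge0.33\,t$ for arbitrarily small $t$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Where $\phi$ has slope 1 we have $dx=da$, so $\ell\ge\phi$. Where it has slope 0 we have $\partial g/\partial x=(da\wedge dg)/(da\wedge dx)$, so $\ell=t-\phi$. Thus each of $\phi$ and $t-\phi$ is locally constant wherever it is not bounded by $\ell$, and both tend to 0.

(2) In dimension 3, let $b_1,b_2$ be a $C$-orthogonal $p$-basis of $F$. The norms on $K$ of $b_1\partial/\partial b_1$ and $b_2\partial/\partial b_2$, together with $e^\ell$, have product $\ge e^t$. Suppose that the first is $\ge e^{t/3}$. The value group of $F$ is dense, so we can take $\gamma\in F$ with $|\gamma|\rho$ slightly less than 1, and then $C$ near 1. Change the coefficient field by $b_1\mapsto b_1(1+\gamma x)$, $b_2\mapsto b_2$. This alters $\partial/\partial x$ by $\gamma b_1\partial/\partial b_1$ times a unit of norm 1. So the old or the new presentation has length $\ge t/3+\log(|\gamma|\rho)$.
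\end{proof}

\section{Systems of inequalities along a path}\label{Sys}

In this section and the next we allow elements to be multiplied by formal positive real constants, which multiply norms and are killed by $d$. All our equations are homogeneous, so this only means measuring each quantity in a suitable unit. We always normalize a final ruling $(F,x)$ so that $\dist(x,F)=1$. Its disc of thickness $t$ then has radius $e^t$.

\begin{Definition}\label{DefSys}
A system with floor $\kappa>0$ on a path is a notion of solution on $B_t$ of level $\lambda\ge\kappa t$. Each solution has members $\omega_1,\ldots,\omega_N$, which are functions or closed forms on $B_t$. They have fixed weights $w_i>0$, with $w_i\kappa\ge1$ for the forms. Put $h(t)=\max_i[\omega_i]_t/w_i$. For some $\delta>0$ we require the following.
\begin{enumerate}
\item[(S1)] A solution on $B_t$ of level $\lambda$ is one on all later discs. It has $h(t)\le\lambda$ and $h(0)\le(1-\delta)\lambda$.
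\item[(S2)] If $\max(h(t),\kappa t,(1-\delta)\lambda)<\lambda'\le\lambda$, there is a solution on $B_t$ of level $\lambda'$ whose members satisfy $[\omega_i'-\omega_i]_t\le(1-\delta)w_i\lambda$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{Rate}
Suppose that there is a solution on $B_{t_0}$ of level $\lambda_0$. Then there is a number $n$ with $\kappa\le n\le\lambda_0/t_0$, called the rate, such that for all small $t$ there are solutions on $B_t$ of every level slightly greater than $nt$. If $n>\kappa$, the path ends with a final ruling and these solutions have $h(t)=nt$.
\end{Lemma}

\begin{proof}
Put $H(t)=\max(h(t),\kappa t)$. Follow a solution of level $\lambda$ along the path until $H$ falls to $(1-\delta/2)\lambda$, as it must by (S1). Then replace it by a solution of level $(1-\delta/3)\lambda$, and repeat. If $H(t_0)$ is already smaller, first lower the level by (S2). If a replacement falls at the time of a step, move it slightly. By (S2) the old and the new $H$ agree for a while after each replacement. So we obtain a continuous function $H$ on $(0,t_0]$, tending to 0, which is locally given by a single solution.

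By Lemma \ref{Slope}, $H$ is convex between steps and its slopes lie in a discrete set. At a step, a slope greater than $\kappa$ drops strictly, and a slope $\le\kappa$ stays $\le\kappa$. Once the slope is $\le\kappa$, we have $H=\kappa t$ from then on, because $H\ge\kappa t$ and $H\to0$. Hence $H$ is convex, and $H=nt$ near 0. Now apply (S2).
\end{proof}

The same argument shows that $\max([\omega]_t,t)$ is convex for a closed form $\omega$ with $[\omega]_0\le 0$.

An Abhyankar field $F$ has no paths, and we use \emph{annuli} in their place. These are the completions $B_t$ of $k[t_1^{\pm1},\ldots,t_d^{\pm1}]$ for the norms in which a monomial $\tau$ with exponent $m$ has $[\tau]_t=\log|\tau|+t\sum|m_i|$. Forms are normed by their coefficients in the $dt_i/t_i$. These norms are power multiplicative, (\ref{dist}) holds, and $[\omega]_t$ is convex.

\begin{Lemma}\label{Annuli}
Let $F$ be Abhyankar and let $(F,x)$ be a ruling with $\dist(x,F)=1$. Suppose that a system on the annuli has a solution. Suppose also that each solution of level $\lambda$ includes an element $c\in B_t$ with $[x-c]_0\le M\lambda$, and that $[c-c']_t\le M\lambda$ in (S2), for a constant $M$. Then $(F,x)$ is not final.
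\end{Lemma}

\begin{proof}
The function $H$ above is again convex, so $H(t)=O(t)$. At the successive replacement times $t$ we thus have $[c-c']_t=O(t)$. The monomials of $c-c'$ of absolute value greater than 1 therefore have bounded exponents, and so lie in a fixed finite set. Since their absolute values are at most $e^{O(t)}$, eventually none of them occurs. Then $|x-c|\le1$.
\end{proof}

\begin{Lemma}\label{Ref}
On a final ruling, let $\omega^{(u)}$ be functions or forms on the small discs $B_u$. Suppose that $[\omega^{(u)}]_u\le O(u)$, and that $[\omega^{(u)}-\omega^{(u')}]_{u'}\le Au$ for $u'<u$, where $A>0$. Then $\max([\omega^{(u)}]_u,Au)=mu$ for small $u$, where $m$ is $A$ or an integer.
\end{Lemma}

\begin{proof}
Where $[\omega^{(u)}]_u>Au$, it is locally given by a single $\omega^{(u_1)}$. So the maximum is convex, tends to 0, and has slopes in $\mathbb Z\cup\{A\}$.
\end{proof}

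The lemma applies equally to $[\partial\beta/\partial x]_u+u$, for functions $\beta$ whose differentials satisfy its hypotheses.

\section{Elimination of defect by a change of ruling}\label{Elim}

In this section $p\ge7$. We prove by induction on $d\le4$ that every complete function field of dimension $d$ which is not Abhyankar has a clean path. Assume this in dimensions less than $d$, and let $K$ have dimension $d$.

Let $(E,y)$ be a final ruling of $K$ which is not clean. Let $q$ be the least slope greater than 1 which occurs, and let $f$ have slope $q$. Let $g_1,\ldots,g_N$ have slope $\le1$. Normalize so that $|df|=|dg_j|=1$. We may change $f$ and the $g_j$ by elements whose differentials have norm less than 1, since this affects no slope on any path.

\begin{Lemma}\label{Add}
We have $q=p^s$. We may take $g_j=g_j(y)$ to be linear over $E$, with $|g_j'|\le1$, and
$$f=P(y)=b+a_0y+a_1y^p+\cdots+a_sy^q\in E[y],$$
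where $|a_0|\le1$, $|da_i|\le1$, and $a=a_s$ has $|da|=1$. For $c\in E$,
\begin{equation}\label{value}
|dP(c)|=|y-c|^q,\qquad|dg_j(c)|\le|y-c|.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume that $f$ and the $g_j$ are polynomials. Fix a small $u$, and expand about a center $c$ with $\log|y-c|$ much smaller than $u$. The terms of $dg_j$ of degree $\ge2$ can then be dropped. Write $f=\sum f_i(y-c)^i$. Since $[f']_u=[f']_0\le0$, the terms with $p\nmid i$ and $i>1$ can be dropped.

Let $D_j$ be the Hasse derivatives. If $p\mid j$ and $j>0$, then $[dD_jf]_u\le(q-j)u$. By the minimality of $q$, this forces $[dD_jf]_u\le u$. A multiple $i$ of $p$ which is not a power of $p$ is a sum $j+j'$ of positive multiples of $p$ with $\binom ij\ne0$. Then $\log|df_i|\le(1-j')u$, so this term can be dropped. If $i$ is a power of $p$, the linear coefficient $f_{i+1}$ of $D_if$ has absolute value less than 1. So $[dD_if]_u\le0$ and $|df_i|\le1$. The dominant term has degree $q$, so $q$ is a power of $p$ and $|df_q|=1$.

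Finally, $|y-c|>1$ for all $c\in E$, and forms on $E$ have the same norm on $E$ and on $K$ by Lemma \ref{Slope}. Computing $d(f-P(c))$ and $d(g_j-g_j(c))$ gives (\ref{value}).
\end{proof}

We want to approximate $y$ by a function $c_0$ on a disc of $E$. Let $\cC$ be a ring of one of the kinds above which contains the coefficients. Suppose that in $\cC$, for some $\phi\ge0$,
\begin{equation}\label{hyp}
[a_0]\le0,\quad[g_j']\le0,\quad[z\,da]\ge[z]\ \text{ for all }z,\quad[da_i]\le\phi\ \ (0<i<s).
\end{equation}
For unknowns $c_0,\ldots,c_s,h_1,\ldots,h_N\in\cC$ put
$$\beta_0=b+a_0c_0+\sum_{0<i<s}a_ic_{i-1}^p,$$
and consider the inequalities
\begin{equation}\label{sys}
\begin{gathered}
{[d\beta_0+c_s\,da]}\le\Lambda_0,\qquad[c_s-c_{s-1}^p]\le\Lambda_1,\\
[c_i-c_{i-1}^p]\le\Lambda_2\quad(0<i<s),\qquad[g_j(c_0)-h_j^p]\le\Lambda_2.
\end{gathered}
\end{equation}
We regard them as inequalities for $c_s$, $c_{s-1}$, $c_{i-1}$ and $h_j$ respectively. Put
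$$\alpha_0=\begin{cases}\Lambda_1/p&\text{if }s=1,\\ \Lambda_2+\phi&\text{if }s>1,\end{cases}\qquad\alpha_1=\Lambda_0,\qquad\alpha_2=\Lambda_1/p.$$
When we say that two elements differ by at most $\alpha$, we mean that their difference has $[\,\cdot\,]\le\alpha$.

\begin{Lemma}\label{Uniq}
Suppose that $0<\Lambda_2\le\Lambda_1$ and $\alpha_i<\Lambda_i$ for $i=0,1,2$.
\begin{enumerate}
\item For two solutions of (\ref{sys}), the forms $d\beta_0$ differ by at most $\alpha_0$, the $c_s$ by at most $\alpha_1$, and the other $c_i$ and the $g_j(c_0)$ by at most $\alpha_2$.
\item Let $\alpha_i\le\Lambda_i'\le\Lambda_i$. In a solution, replace each unknown by one which satisfies its own inequality with bound $\Lambda'$, the other unknowns having their old values. The new unknowns together solve (\ref{sys}) with bounds $\Lambda'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $x\ge1$ be least such that the $c_s$, the $c_{s-1}^p$ and the other $c_i^p$ differ by at most $x\Lambda_0$, $x\Lambda_1$ and $x\Lambda_2$. The quantities in (1) then differ by at most $x\alpha_i$. Subtracting the two sets of inequalities replaces $x\Lambda_i$ by $\max(\Lambda_i,x\alpha_i)$. So $x=1$, which proves (1). In (2) the unknowns change by at most the same amounts. So in each inequality the other unknowns contribute an error of at most $\alpha_i$.
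\end{proof}

Put $w_2=1$. Put $w_1=1$ if $s=1$ and $w_1=4$ if $s>1$, and put $w_0=0.99\,w_1$. Consider a path of $E$ on which $[da]$ has slope $\le1$ throughout and (\ref{hyp}) holds with $\phi=2.5\,t$. A \emph{solution of level $\lambda\ge1.25\,t$} on $B_t$ is a solution of (\ref{sys}) with
$$\Lambda_0=w_0\lambda-[da]_t,\qquad\Lambda_1=w_1\lambda,\qquad\Lambda_2=\lambda.$$
Its members are $da\wedge d\beta_0$ of weight $w_0$, the form $dc_s$ of weight $w_1$, and the forms $dc_i$ $(0<i<s)$ and $dg_j(c_0)$ of weight 1.

This is a system with floor $1.25$, which we call the \emph{first system}. Indeed, $0\le[da]_t\le t$, so each $\Lambda_i-\alpha_i$ is at least a fixed positive multiple of $\lambda$. Then (S2) follows from (\ref{dist}), (\ref{quot}) and Lemma \ref{Uniq}(2). By (\ref{value}), the choices $c_i=c^{p^i}$ with $c$ near $y$ give solutions in $E$ of arbitrarily small level. Comparison with them by Lemma \ref{Uniq}(1) gives (S1). They also give solutions on the small discs.

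We may adjust the coefficients as follows. Translate $y$ by some $c$ near it; this acts on solutions by $c_i\mapsto c_i-c^{p^i}$. Then $|y|$ is near 1, and by Lemma \ref{Uniq}(1) the solutions of small level on small discs have all $[c_i]$ small. So we can change $a_0$ and the $g_j'$ by given elements of norm less than 1, and the other coefficients by given elements whose differentials have norm less than 1. This does not affect the slopes of $f$ and the $g_j$, or these solutions. In particular we can place the coefficients in the discs of any path, so the first system is defined near the end of every clean path.

\begin{Lemma}\label{Zero}
The field $E$ is not Abhyankar. If $a_1,\ldots,a_s$ have slope $\le1$ on a final ruling $(F,x)$ of $E$, then $a$ has slope $0$.
\end{Lemma}

\begin{proof}
Suppose that $E$ is Abhyankar. Take the coefficients to be Laurent polynomials, with $a$ a monomial. On the annuli use $\Lambda_0=w_0\lambda$ and the member $da/a\wedge d\beta_0$. Now (\ref{hyp}) fails only by $O(t)$. Since $\Lambda_i-\alpha_i$ is a positive multiple of $\lambda$, this is harmless if the floor is large. Lemma \ref{Annuli}, applied to $c_0$, contradicts the finality of $(E,y)$.

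Now suppose that $a$ has slope 1. We may assume that $b\in F[x]$, that $a_0\in F$, and that $e_i=\partial a_i/\partial x\in F$ for $i\ge1$. Then $|e_i|\le1=|e_s|$. The Hasse derivatives $D_j$ in $x$ have norm $\le1$ on $E$. For $c\in F[x]$, (\ref{value}) shows that
$$D_{qj}D_1P(c)=D_{qj+1}b+a_0D_{qj+1}c+\sum_{i\ge1}e_i(D_{qj/p^i}c)^{p^i}$$
has absolute value at most $|y-c|^q$. Replace each $D_jc$ by an unknown $\zeta_j$ and set these expressions equal to zero. Taking $\zeta_j=0$ for large $j$, we can solve them over the algebraic closure of $E$ by descending induction on $j$. The same induction gives $|D_jc-\zeta_j|\le|y-c|$. Hence $|y-\zeta_0|\le1$, again contradicting finality.
\end{proof}

Call a final ruling of $E$ \emph{suitable} if $a_1,\ldots,a_s$ have slope $\le1$ on it.

\begin{Lemma}\label{First}
Suppose that $E$ has an infinite path, or a suitable ruling on which the first system has rate $n<p$. Then $K$ has a path on which eventually the $g_j$ have slope $\le1$ and $f$ has slope $<q$.
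\end{Lemma}

\begin{proof}
Take a solution of level $\lambda$ on $B_t$, and put $c=c_0$. By induction, $[c^{p^i}-c_i]\le p^{i-1}\lambda$. We have
$$dP(c)=(d\beta_0+c_s\,da)+\sum_{0<i<s}(c^{p^{i-1}}-c_{i-1})^p\,da_i+(c^q-c_s)\,da.$$
So $[y-c]_0\le\lambda/p$ by (\ref{value}). On $B_t\langle(y-c)/e^{\lambda/p}\rangle$ we get
$$[df]\le\max_{1\le i\le s}\big(p^{i-1}\lambda+[da_i]_t\big),\qquad[dg_j]\le\lambda.$$

On an infinite path we have $[da_i]_t\le t$. By Lemmas \ref{Rate} and \ref{Length} we can take $\lambda=1.26\,t$ and a presentation of length $\ell\ge0.33\,t$. Since $2.26/0.33<7$, this gives $[df]<q\ell$ and $[dg_j]<p\ell$. On a suitable ruling we have $\ell=t$, $[da]_t=0$ and $[da_i]_t\le t$, and we can take $\lambda<pt$. The same two inequalities follow.

They persist on the disc of Lemma \ref{Exch}, which has thickness $\ge\ell$. Take a path from that disc. If it is infinite, it is clean. Otherwise a final slope greater than 1 is at most every earlier slope, by Lemma \ref{Slope}. So $f$ has final slope $<q$, and the $g_j$ have final slope $<p$, hence $\le1$.
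\end{proof}

\begin{Lemma}\label{Second}
Suppose that the first system has rate $n\ge p$ on a suitable ruling $(F,x)$ of $E$. Then $E$ has an infinite path, or a suitable ruling with rate at most $0.94\,n$.
\end{Lemma}

\begin{proof}
The field $F$ is not discretely valued, so it has dimension 2. Assume for now that it is not Abhyankar. By induction it has a path $(B_t)$. This path is infinite, because its coefficient fields are discretely valued. By Lemma \ref{Zero} we may assume that the coefficients lie in $B_t[x]$, that $a,a_0,g_j'\in B_t$, and that the other $a_i$ are linear in $x$. Take $\kappa$ from Lemma \ref{Length}(1). We construct a second system on $(B_t)$, with floor $\kappa'=1.001\,\kappa$.

For $\lambda\ge\kappa't$ and $\gamma\in B_t$ with $[x-\gamma]_0\le\lambda/2$, put
$$X=x-\gamma,\qquad\cC=B_t\langle X/e^{\lambda/2}\rangle.$$
We allow $t=0$, with $B_0=F$. Define a derivation $\vartheta$ of $B_t$ by $da\wedge dg=\vartheta(g)\,\omega$, where $\omega$ is a fixed generator of the 2-forms with $|\omega|=1$. It has norm $\le1$. Extend it to $\cC$ by $\vartheta X=0$, and write $[\beta]'=[\partial\beta/\partial X]+\lambda/2$. Since $0\le t-[da]_t\le\lambda$, formula (\ref{quot}) gives
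\begin{equation}\label{trans}
\max([\beta]',[\vartheta\beta])\le\inf_z\,[d\beta+z\,da]\le\lambda+\max([\beta]',[\vartheta\beta]).
\end{equation}
Equality holds on the left when $t=0$. Changing the center $\gamma$ of $\cC$ changes $\vartheta\beta$ by at most $[\beta]'$.

\emph{Step 1: a series which locates $x$.} Put
$$L_1=3+\frac{w_1n}2,\quad L_2=3+\frac n2,\quad A_2=\frac{L_1}p,\quad A_0=\begin{cases}L_1/p&\text{if }s=1,\\ L_2+2&\text{if }s>1.\end{cases}$$
Below, $\epsilon>0$ is small and $\eta>0$ is much smaller. By Lemma \ref{Rate}, the first system has a solution of level at most $(n+\eta)u$ on the disc of $(F,x)$ of each small thickness $u$. We call these the \emph{reference solutions}, and use for them a center with $[x-\gamma]_0\le u/2$.

Let $\beta$ be one of $\beta_0$, $c_i$, $g_j(c_0)$. Suppose that the forms $d\beta$ of the reference solutions at $u$ and $u'<u$ differ by at most $2Au$. By Lemma \ref{Ref} there are $M\ge M'\ge A$ such that, for the reference solutions,
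$$\max([\beta]',2Au)=2M'u,\qquad\max([\vartheta\beta],2M'u)=2Mu.$$
To the pair $(\beta,A)$ we attach an unknown $z$ and the inequalities
\begin{equation}\label{aux}
[\beta]'\le(M'+\epsilon)\lambda,\quad[\vartheta\beta]\le(M+2\epsilon)\lambda,\quad[d\beta+z\,da]\le(M+1+3\epsilon)\lambda.
\end{equation}
In the reference solutions we choose $z$ with $[d\beta+z\,da]\le(2M+\eta)u$. If $M'>A$, put $\Phi=\partial\beta/\partial X$ and $m=2M'-1$. If $M>M'=A$, put $\Phi=\vartheta\beta$ and $m=2M$.

Do this first for $(\beta_0,A_0)$, with $z=c_s$. Lemma \ref{Uniq} justifies this, and permits the new choice of $c_s$ if one is needed. Put $L_0=A_1=M+1+3\epsilon$. Since $2A_0<w_0n$, we have $2M\le w_0(n+\eta)$. Hence
\begin{equation}\label{ineq1}
A_0<L_0,\qquad A_1<L_1-2,\qquad A_2<L_2-2.
\end{equation}

If $\Phi$ is not yet defined, then $M=A_0$, so the member $da\wedge d\beta_0$ does not attain the rate. By Lemmas \ref{Rate} and \ref{Ref}, another member $d\beta$, of weight $w_i$ with $i=1$ or $2$, has $[d\beta]=w_inu$ for all small $u$. We claim that
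\begin{equation}\label{ineq2}
A_i+1+3\epsilon<w_in/2.
\end{equation}
For $i=1$ and $s=1$ this follows from $2+(3+n/2)/7<n/2$. For $i=1$ and $s>1$ it follows from $7+n/2<2n$. For $i=2$ it follows from $1+(3+2n)/7<n/2$. All three hold because $n\ge7$. Now repeat the construction for $(\beta,A_i)$, with a new unknown $z$. If $\Phi$ is still not defined, put $\Phi=z$ and $m=w_in$.

In every case $m$ is a positive integer, since all $A_i>1/2$. The reference solutions have $[\Phi]=mu$, and their series $\Phi$ for nearby $u$ differ by at most $m'u$, with a constant $m'<m$. So for a small $\eta'>0$, a single $\Phi$ has slope exactly $m$ for thickness between $(1-2\eta')u$ and $u$. At thickness $(1-\eta')u$, its term of degree $m$ therefore exceeds all its other terms by at least $\eta'u$. The coefficients of $X^m$ for nearby $u$ differ by at most a negative multiple of $u$, so the same holds between each of them and a fixed $\xi\in\bigcup B_t$ with $|\xi|=1$. Let $p^l$ be the largest power of $p$ dividing $m$, and put
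$$R=\xi^{-1}\binom m{p^l}^{-1}D_{m-p^l}\Phi,$$
using Hasse derivatives in $X$. Choose $r_0<r_1<\cdots<r_l<1/2$, all very close to $1/2$.

\emph{Step 2: the second system.} A solution of small level $\lambda$ on $B_t$ consists of a center $\gamma$, elements $c_i,h_j$ (and $z$, if present) of $\cC$, and elements $z_0,\ldots,z_l$ of $B_t$ with $z_l=0$. They must satisfy the following.
\begin{enumerate}
\item[(a)] The inequalities (\ref{sys}) with $\Lambda_i=L_i\lambda$, the inequalities (\ref{aux}), and $[da_i]\le2\lambda$ for $0<i<s$.
\item[(b)] For each member $d\beta$ of the first system of weight $w_i$, $i=1,2$, the terms $\beta_jX^j$ of $\beta$ with $j\ge2(L_i-2)$ satisfy $[d(\beta_jX^j)]\le(L_i-2)\lambda$.
\item[(c)] $[R-X^{p^l}-z_0]\le p^lr_0\lambda$, and $[z_{j-1}-z_j^p]\le p^{l-j+1}r_j\lambda$ for $1\le j\le l$.
\end{enumerate}
These give bounds of the form $[G]\le L\lambda$ for the following $G$: the series $\partial\beta/\partial X$ and $\vartheta\beta$ in (\ref{aux}), the series $R-X^{p^l}-R(0)$, the forms $da_i$, and the forms $d\beta$ in (b). Give the coefficient of $X^j$ in $G$ the weight $L-j/2$. For an exact form $d\sum\beta_jX^j$, the coefficient means $\beta_j$ if $p\nmid j$ and $d\beta_j$ if $p\mid j$. The members of the second system are the coefficients of positive weight, other than those covered by (b), together with the $dz_{j-1}$, of weight $p^{l-j+1}r_j$. All the forms among them have weight $\ge2$, and $2\kappa'\ge1$.

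The reference solutions with $(1-\eta')u=\lambda/2$ and all $z_j=0$ are solutions for $t=0$. They satisfy each inequality with a fixed multiple of $\lambda$ to spare. Approximating one of them gives a solution for some $t>0$.

\emph{Step 3: comparison.} Take two solutions on the same ring $\cC$, with centers $\gamma$ and $\gamma+h$. By (\ref{ineq1}), Lemma \ref{Uniq} applies with $\alpha_i=A_i\lambda$. In (\ref{aux}), the $d\beta$ thus differ by at most $A\lambda$, the $\vartheta\beta$ by at most $(M'+\epsilon)\lambda$, and the $z$ by at most $(M+1+3\epsilon)\lambda$. By the choice of $\Phi$ and (\ref{ineq2}), the two $\Phi$ differ by at most $m''\lambda$, with a constant $m''<m/2$. So the two $R$ differ by less than $p^lr_0\lambda$. Then (c) gives successively
$$[h^{p^{l-j}}+z_j-z_j']\le p^{l-j}r_j\lambda\qquad(0\le j\le l).$$
In particular $[h]\le r_l\lambda$.

Translation by $h$ changes a series or exact form $G$ by at most $[G]-(1/2-r_l)\lambda$. Hence corresponding members of weight $w$ differ by at most $(1-\delta)w\lambda$, for a fixed $\delta>0$. All these comparisons are strict, so they remain valid for solutions of slightly different levels. Comparing a solution with a reference solution at $t=0$ proves (S1), and shows that $[x-\gamma]_0\le r_l\lambda$.

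\emph{Step 4: improvement.} Let $\lambda'$ be as in (S2), and restrict a solution to the ring $\cC'$ of radius $e^{\lambda'/2}$. Each bound $[G]\le L\lambda'$ holds there. For the members this is the hypothesis. The coefficients of weight $\le0$, and those in (b), decrease at least proportionally with the radius.

By (\ref{dist}) and (\ref{trans}), each inequality of (\ref{sys}) can now be solved for its own unknown at level $\lambda'$. Do this, using Lemma \ref{Uniq}(2). Then solve for $z$, put $z_0=R(0)$, and solve successively for $z_1,\ldots,z_l$, allowing $z_l\ne0$. Each $z_j$ changes by at most $p^{l-j}r_j\lambda$. As in Step 3, all these changes are below the bounds of the other inequalities at level $\lambda'$, if $\delta$ is small. Finally replace $\gamma$ by $\gamma-z_l$ and $z_j$ by $z_j-z_l^{p^{l-j}}$. This preserves $\cC'$ and (a), (b), (c), and restores $z_l=0$. With Step 3, this proves (S2).

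\emph{Step 5: conclusion.} By Lemmas \ref{Rate} and \ref{Length}(1), some $B_t$ has a solution of level $\lambda\le1.01\,\ell(t)$. Apply Lemma \ref{Exch} to $(F,x)$, $B_t$ and $\gamma$. We get a disc $B'$ of $E$ of thickness $t_0\ge\lambda/1.01$, on which $a$ is a constant or the variable, up to a $p$-th power.

Take a path from $B'$. On it $[da]$ has slope $\le1$ throughout. Also $[da_i]_{t'}\le2.02\,t'$ for all $t'\le t_0$, by (a) and convexity. So the first system is defined on the whole path. On $B'$ we have $[da]\le\lambda$, and
$$\max\Big(\frac{L_0+1}{w_0},\frac{L_1}{w_1},L_2\Big)=3+\frac n2\le\frac{13}{14}\,n.$$
Thus the $c_i,h_j$ give a solution on $B'$ of level $0.94\,nt_0$. If the path is not infinite, it ends with a final ruling of rate $\le0.94\,n$, by Lemma \ref{Rate}. There the $a_i$ with $|da_i|=1$ have slope $<p$, hence $\le1$, and the others can be replaced by 0. So this ruling is suitable.

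It remains to exclude the case where $F$ is Abhyankar. Carry out Steps 1--4 on the annuli, with $a$ and $\xi$ monomials and $\vartheta$ the torus invariant derivation of norm 1 which kills $a$. The bounds (\ref{hyp}) and $[\xi^{\pm1}]\le0$ fail only by $O(t)$. They are used only in strict comparisons, so this is harmless if the floor is large. Lemma \ref{Annuli}, applied to $\gamma$, then contradicts the finality of $(F,x)$.
\end{proof}

We use the following theorem of Temkin (Section 3.2 \cite{T1}). \emph{Let $F$ be a complete, nontrivially valued field of characteristic $p$, and let $\zeta$ be a point of type $1$ or $4$ on the analytification of a curve over $F$. After a finite purely inseparable extension $F_1/F$ and normalization, $\zeta$ has a neighborhood which is a disc over a finite extension of $F_1$.}

\begin{Proposition}\label{Ruled}
If $p\ge7$, every complete function field $K$ of dimension $d\le4$ which is not Abhyankar has a ruling, and has a clean path.
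\end{Proposition}

\begin{proof}
We first show that if $K$ has a ruling, then it has a clean path. Suppose not. Then every path ends with a final ruling. Choose a final ruling, and elements $g_1,\ldots,g_N$ of slope $\le1$ whose differentials are orthogonal over $K^p$, with $N<p^d$ as large as possible. Subject to this, take the least slope $q>1$ as small as possible, and let $f$ have slope $q$. Then $dg_1,\ldots,dg_N,df$ are orthogonal over $K^p$, since otherwise $f$ would have slope $\le1$.

By Lemma \ref{Zero} and induction, $E$ has a clean path. Repeated use of Lemma \ref{Second} gives the hypothesis of Lemma \ref{First}. So $K$ has a final ruling on which the $g_j$ have slope $\le1$ and $f$ has slope $<q$. This contradicts the choice of $N$ or of $q$.

By Lemma \ref{Linear} and the remark after Lemma \ref{Cohen}, the existence of a ruling therefore passes to purely inseparable extensions of degree $p$.

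Now write $K$ as the completion of a function field $L$. Let $F$ be the completion of a subfield of $L$ of dimension $d-1$ with the same rational rank. Then $K$ is the completed residue field of a point of type 1 or 4 on a curve over $F$. By Temkin's theorem, a finite purely inseparable extension $K'$ of $K$ has a ruling. So does $K'^{\,p^j}$, which is contained in $K$ for large $j$. From it we reach $K$ by adjoining $p$-th roots one at a time.
\end{proof}

\section{An algorithm for reduction of multiplicity}

Let $L$ be a function field of dimension 4 with a real valuation $\nu$ of rational rank $r\le3$. Let $L^h$ be its henselization, with valuation ring $V$. Recall that $L^h$ is the separable closure of $L$ in its completion. Also $V$ is the union of the henselizations of the normal algebraic local rings of $L$ dominated by $\nu$.

\begin{Lemma}\label{Hens}
Let $p\ge7$. There are a function field $L_0\subset L^h$ of dimension $3$ and rational rank $r$, and an element $y$, such that $L^h=L_0(y)^h$.
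\end{Lemma}

\begin{proof}
Let $K$ be the completion of $L$. If $[K:K^p]=p^4$, then $K$ has a ruling $(F,y)$, where $F$ is the completion of a function field $L_0$. A separating transcendence basis of $L_0$, together with $y$, is a $p$-basis of $K$. By Lemma \ref{Cohen}, after an automorphism of $K$ we may assume that this basis lies in $L$. Then $L$ and $L_0(y)$ are both dense in $K$, and both are finite and separable over the field which the basis generates. So they have the same henselization.

Otherwise, take a separating transcendence basis $x_1,\ldots,x_4$ of $L$. Some $\partial/\partial x_i$ is unbounded on $k(x_1,\ldots,x_4)$. So $y=x_i$ has distance 0 from the algebraic closure of $M=k(x_j:j\ne i)$. The field $M^{\rm sep}(y)^h$ then has algebraically closed completion, so it is separably closed and contains $L$. By Galois theory, $L^h=L_0\cdot M(y)^h$ for a finite separable extension $L_0$ of $M$.
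\end{proof}

Suppose that a regular local ring dominated by $V$ has parameters $u_1,u_2,\ldots$ such that $\nu(u_1),\ldots,\nu(u_r)$ are rationally independent. A \emph{monomial} will mean a unit times a monomial in $u_1,\ldots,u_r$, and we put $\ee=u_1\cdots u_r$.

\begin{Lemma}\label{Three}
Let $S$ be an algebraic local ring, dominated by $V$, of a field of dimension $3$ and rational rank $r$. Let $Z$ be a finite set of nonzero elements of this field. Then $S$ is contained in a regular algebraic local ring $S'$ of the same field, with parameters as above, such that the following hold.
\begin{enumerate}
\item The elements of $Z\cap V$ are monomials. Those of $Z\cap\mm_V$ and of $\mm_S$ lie in $\ee S'$.
\item Every element of $S'$ is a quotient $a/b$ with $a,b\in S$ and $b$ a monomial in $S'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Add to $Z$ elements whose values form a rational basis. For $z\in Z\cap\mm_V$ add also $z^j/b$, with $0\ne b\in\mm_S$ and $j$ large. Let $0\ne g\in\mm_S$ be a multiple of the numerators and denominators of $Z$, with $S[1/g]$ regular. Blow up the ideals $(a,b)+\mm_S^j$ for $a/b\in Z$, and $(g)+\mm_S^j$, where $j$ is large. Since $\nu$ has rank one, the local ring at the center contains $Z\cap V$, and in it $g$ and $\mm_S$ have the same radical.

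By Theorem 1.1 \cite{CP3} we can resolve its singularities without changing the locus $g\ne0$. The new local ring is a localization of a ring $S[z_1,\ldots,z_j]$. The ideal $I\subset S$ of common denominators of the $z_i$ vanishes there only on $g=0$. By embedded resolution and principalization in regular threefolds (\cite{A}, \cite{C}), blowing up regular centers inside $g=0$ makes $gI$ a normal crossings divisor. Perron transforms (\cite{Z}, Section 4 \cite{CM}) then reduce its components to $r$ with independent values. This gives (1).

The quotients in (2) which lie in $S'$ form a local ring, closed under division by its monomials. It contains the $z_i$, since $IS'$ is generated by a monomial in $I$. The later blow ups only divide by factors of powers of $g$. This gives (2).
\end{proof}

A \emph{chart} is a subring $A=k\{u_1,u_2,u_3,y\}$ of $V$ with parameters as above, where braces denote the henselization at the origin of a polynomial ring. Put $A_0=k\{u_1,u_2,u_3\}$. For a subring $S\subset A$, let $\langle S\rangle_A$ be the smallest $\ee$-adically closed subring of $A$ which contains $S$ and is closed under division, within $A$, by its monomials.

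A chart $A'\supset A$ is a \emph{transform} of $A$ if monomials of $A$ are monomials of $A'$, if $\mm_A\subset\ee'A'$, and if $\langle A\rangle_{A'}$ is $\mm_{A'}$-adically dense. In that case,
\begin{equation}\label{dense}
\text{if $\langle S\rangle_A$ is $\mm_A$-adically dense, then $\langle S\rangle_{A'}$ is $\mm_{A'}$-adically dense,}
\end{equation}
because $\langle S\rangle_{A'}$ contains $\langle S\rangle_A$, and hence $A$. In particular transforms can be composed.

Let $c,\pi$ lie in the quotient field of $A_0$, with $|y-c|<|\pi|<1$. Apply Lemma \ref{Three} to a large algebraic local ring with henselization $A_0$, with the $u_i$, $c$ and $\pi$ in $Z$. Then $S'\{(y-c)/\pi\}$ is a transform of $A$. We call it a \emph{basic transform}.

\begin{Proposition}\label{Alg}
Suppose that $g\in A$ has order $m=\ord g(0,0,0,y)$ with $0<m<\infty$. Then in some transform of $A$, $g$ is a monomial times an element of order less than $m$.
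\end{Proposition}

\begin{proof}
We may assume that $g\in A_0[y]$ is a Weierstrass polynomial. Let $F$ be the completed quotient field of $A_0$, and let $\rho=\dist(y,F)$. After a basic transform with $Z$ large, the new order is the number of roots $\alpha$ of $g$ with $|\alpha-c|<|\pi|$. This settles the case $\rho=0$.

Suppose that $\rho>0$ and $F$ is discretely valued. Then $r=1$, and $\rho=|y-c|\notin|F|$ for some $c$. This is the situation of Theorem 6.1 \cite{CM}. By Lemma \ref{Three}, make $c$ and the coefficients of $g$ in $y-c$ monomials in $u_1$. Write $\nu(y-c)/\nu(u_1)=j/l$ in lowest terms, so $l\ge2$. Perform the Perron transform
$$u_1=v^l(Y+\gamma)^{a},\qquad y-c=v^j(Y+\gamma)^{b},\qquad lb-ja=1,\quad\gamma\in k^\times.$$
The terms of $g$ of least value have exponents congruent modulo $l$. So the new order is at most $m/l$.

Now suppose that $\rho>0$ and $|F^\times|$ is dense. If some root of $g$ is at distance greater than $\rho$ from $y$, a basic transform suffices. Otherwise Lemma \ref{Step} applies. By continuity of roots we may take its polynomial $Q$, of degree $n\ge2$, over the quotient field of $A_0$. Put $\theta=|Q(y)|/\rho^n<1$. After a basic transform with $|\pi|$ near $\rho$, and rescaling $Q$, we may assume the following.
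\begin{itemize}
\item $Q\in A_0[y]$, $|Q|<\theta$ and $\rho^n>\theta^{1/8}$.
\item $g=\sum_{j\le m/n}\gamma_jg_jQ^j$, where each $\gamma_j$ is a monomial or zero, and each $g_j\in A_0[y]$ has degree less than $n$ and a unit coefficient.
\item $A_0$ has a monomial $\pi_0$ with $\theta^{7/8}<|\pi_0|<\theta^{1/8}$.
\end{itemize}
By Lemma \ref{Step}(1), $|g_j|>\theta^{1/8}$. The derivation $\partial=\partial/\partial Q$ of $F'\langle Q/\sigma\rangle$ has norm $1/\sigma$, and
$$1=\partial Q=\sum_iu_i\frac{\partial Q}{\partial u_i}\cdot\frac{\partial u_i}{u_i}+\frac{\partial Q}{\partial y}\cdot\partial y.$$
Taking $\sigma$ near $\rho^n$, we find that one of the elements $\Delta=u_i\,\partial Q/\partial u_i$ or $\Delta=\partial Q/\partial y$ has $|\Delta|>\theta^{1/8}$.

For $h\in A$, let $h(T)$ be the result of the corresponding substitution $u_i\mapsto u_i(1+T)$ or $y\mapsto y+T$. Then $Q(T)\equiv Q+\Delta T$ modulo $T^2$. By Hensel's lemma there is $\tau\in V$ with $Q(\tau)=0$ and $|\tau|<\theta^{7/8}$. Put $\bar h=h(\tau)$. The image $\bar A$ contains three of the coordinates, and $\bar Q=0$. So $\bar A$ has transcendence degree 3, and it has rational rank $r$.

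Apply Lemma \ref{Three} to a large algebraic local ring in $\bar A$. Let $Z$ contain the images of the coordinates, of $\Delta$ and of the $g_j$. Let it also contain $\bar\pi_0/\bar\Delta$, the $\bar\pi_0/\bar g_j$, and the ratios of the nonzero elements $e_j=\bar\gamma_j\bar g_j(\bar\Delta\bar\pi_0)^j$. Put $Y=\tau/\bar\pi_0$ and $A'=S'\{Y\}$.

Inverting the substitution shows that $A\subset A'$, that $h\equiv\bar h$ modulo $\tau$, and that each $u_i/\bar u_i$ is a unit. So monomials remain monomials, and $\mm_A\subset\ee'A'$. Also $g_j/\bar g_j$, $\Delta/\bar\Delta$ and $Q/(\Delta\tau)$ are units. Since $Q/\Delta^2\in\ee'A'$, the iteration $T\mapsto T-Q(T)/\Delta$ converges $\ee'$-adically from 0 to $\tau$. Hence $\langle A\rangle_{A'}$ contains $\tau$, then $\bar A$ by Taylor's formula, and then $S'$ and $Y$. So $A'$ is a transform of $A$.

In $A'$ we have $g=\sum_{j\le m/n}(\text{unit})\,e_jY^j$, and one of the $e_j$ divides all the others. So the new order is at most $m/n$.
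\end{proof}

\section{Reduction of multiplicity under an arbitrary projection}

\begin{Theorem}\label{Main}
Let $k$ be algebraically closed of characteristic $p\ge7$, and let $L/k$ be a function field of dimension at most $4$. Then every valuation $\nu$ of $L/k$ admits local uniformization.
\end{Theorem}

\begin{proof}
Consider the local domains which are essentially of finite type over $k$ and have transcendence degree $\le4$. This class is closed under homomorphic images and under localizations of finitely generated birational extensions. By Theorem 1.1 \cite{NS}, local uniformization holds for all valuations centered on such a class if it holds for those of rank one. If $L$ has dimension $\le3$, or the residue field of $\nu$ is transcendental over $k$, we can pass to a local ring of dimension $\le3$ and use \cite{CP3}. Abhyankar valuations are covered by \cite{KK}. So we are in the situation of the previous section.

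Write $L^h=L_0(y)^h$ as in Lemma \ref{Hens}, with $|y|$ small. Let $S_0$ be a regular local ring of $L_0$ as in Lemma \ref{Three}. Let $S$ be the localization of $S_0[y]$ at the center of $\nu$. We start from the chart $S^h$.

We claim that, for any finite set of nonzero elements of $V$, there is a transform of $S^h$ in which they are all monomials. A basic transform makes any nonzero polynomial in $S_0[y]$ a monomial times an element of finite order. Repeated use of Proposition \ref{Alg} then makes it a monomial. So finitely many elements of $L_0(y)\cap V$ become quotients of monomials. If $r=1$ they are monomials. If $r>1$ the value group of $A_0$ is dense, and a further basic transform makes them monomials. Since charts are henselian and $L^h=L_0(y)^h$, any finite subset of $V$ therefore lies in a transform. Every element of $V$ is an element of $L_0(y)$ times a unit of $V$, so the claim follows. Applying it to $z^j/b$, with $0\ne b\in\mm_S$, we can also make given elements $z\in\mm_V$ divisible by $\ee$.

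Let $R$ be an algebraic local ring of $L$ dominated by $\nu$. After enlarging $R$, we may assume that it is normal and that $S\subset R^h$. Choose a transform $A$ of $S^h$ with $R\subset A$ and $\mm_R\subset\ee A$. The $\ee$-adic closure of $L\cap A$ contains $R^h$, and it is closed under division by its monomials. So it contains $\langle S\rangle_A$, which is $\mm_A$-adically dense by (\ref{dense}). Hence there are $v_1,\ldots,v_4\in L\cap A$ which generate $\mm_A$.

Let $R'\subset A$ be the normalization of $R[v_1,\ldots,v_4]$, localized at the center of $\nu$. The map $\widehat{R'}\to\widehat A$ is surjective, and $\widehat{R'}$ is a domain of dimension 4. So the map is an isomorphism, and $R'$ is regular.
\end{proof}

\begin{Corollary}\label{Cor}
Let $p\ge7$ and $m\le5$. Let $f\in T=k[x_1,\ldots,x_m]$ be irreducible, and let $\nu$ be any valuation of the quotient field of $T/(f)$ centered at the origin. Then there is a regular algebraic local ring $T'$, with $T\subset T'\subset T_{(f)}$, in which the strict transform $f'$ of $f$ is a regular parameter and such that $\nu$ dominates $T'/(f')$.
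\end{Corollary}

\begin{proof}
By Theorem \ref{Main} there is a ring $T_1=T[a_1/b,\ldots,a_j/b]$, with $b\notin(f)$, such that $T_1/I$ lies in the valuation ring and is regular at the center of $\nu$. Here $I=T_1\cap fT_{(f)}$. Choose $N$ with $b^NI\subset fT_1$, and put $f'=f/b^N$. Then $T_1[f']/(f')=T_1/I$. Let $T'$ be the localization of $T_1[f']$ at the center of $\nu$. Since $T'/(f')$ is regular, so is $T'$, and $f'$ is a regular parameter.
\end{proof}

\end{document}
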